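\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\one{\mathbf 1}
\def\cR{\mathcal R}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cJ{\mathcal J}
\def\cG{\mathcal G}
\def\sC{\mathsf C}

\title[Energy levels in Struwe's decomposition]{Quantitative estimates of the energy levels in Struwe's decomposition of sign-changing functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u\in\dot H^1(\R^n)$ have energy $E(u)$ and deficit $\Gamma(u)=\|\Delta u+|u|^{\frac4{n-2}}u\|_{H^{-1}}$. By Struwe's theorem, a function with bounded energy and small deficit splits into bubbles. For $u\ge0$, the work of Figalli--Glaudo and Deng--Sun--Wei makes this quantitative and places $E(u)$ within $O(\Gamma(u))$ of a multiple of the energy of a Talenti bubble. When $u$ changes sign the bubbles are not classified, and for $n\ge5$ it was, to our knowledge, unknown whether their energies can fill an interval. We prove that in every dimension, and for every $\eta\in(0,1]$, the energies of all $u$ with $\|\nabla u\|_{L^2}\le\Lambda$ and $\Gamma(u)\le\e$ can be covered by intervals $I_j$ with
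\[\sum_j|I_j|^\eta\le C\e^\theta,\qquad\theta=\theta(n,\Lambda,\eta)>0.\]
Hence the Palais--Smale levels form a closed set of Hausdorff dimension zero. Nothing is assumed about the bubbles. We also treat fractional orders, and the Brezis--Nirenberg and Lane--Emden problems on smooth bounded domains.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main results}
Let $n\ge3$, $q=2^*=\frac{2n}{n-2}$ and $p=q-1$. The Sobolev inequality on $\dot H^1(\R^n)$ leads to the functional
\[E(u)=\frac12\int|\nabla u|^2-\frac1q\int|u|^q\]
and to its Euler--Lagrange equation
\begin{equation}\label{EL}
\Delta u+|u|^{p-1}u=0\quad\text{in }\R^n.
\end{equation}
We put $\Gamma(u)=\|\Delta u+|u|^{p-1}u\|_{H^{-1}}$, and we call every nonzero solution of \eqref{EL} in $\dot H^1(\R^n)$ a \emph{bubble}. The positive bubbles are the Talenti bubbles \cite{CGS}, which all have the same energy $E_1$. Functions with small deficit are described by the following form of the global compactness theorem.

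\begin{theorem}[Struwe \cite{St}]\label{thm:struwe}
Let $(u_k)$ be bounded in $\dot H^1(\R^n)$ with $\Gamma(u_k)\to0$. Along a subsequence, there are bubbles $W_1,\dots,W_\nu$, points $z_{i,k}$ and scales $\lambda_{i,k}$ such that
\[u_k-\sum_{i=1}^\nu\lambda_{i,k}^{\frac{n-2}2}W_i(\lambda_{i,k}(\cdot-z_{i,k}))\to0\ \text{ in }\dot H^1,\qquad E(u_k)\to\sum_{i=1}^\nu E(W_i).\]
If $u_k\ge0$, the $W_i$ are Talenti bubbles.
\end{theorem}

For non-negative functions the sharp quantitative version is known. Ciraolo, Figalli and Maggi \cite{CFM} settled the case of one bubble, Figalli and Glaudo \cite{FG} the dimensions $n\le5$, and Deng, Sun and Wei \cite{DSW} the dimensions $n\ge6$.

\begin{theorem}[\cite{CFM,FG,DSW}]\label{thm:DSW}
Let $u\ge0$ and $\|\nabla u\|_{L^2}\le\Lambda$, and let $\Gamma=\Gamma(u)$ be small. There is a sum $\sigma$ of Talenti bubbles, with mutual interactions of size $O(\Gamma)$, such that
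\[\|\nabla(u-\sigma)\|_{L^2}\le C(n,\Lambda)\begin{cases}\Gamma&\text{if }3\le n\le5,\\ \Gamma|\log\Gamma|^{1/2}&\text{if }n=6,\\ \Gamma^{p/2}&\text{if }n\ge7.\end{cases}\]
\end{theorem}

It follows that $|E(u)-\nu E_1|\le C\Gamma(u)$ for an integer $\nu$. Theorem \ref{thm:DSW} has been extended to fractional orders \cite{CKW}, and Jin, Xiong and Zhou \cite{JXZ} proved \L ojasiewicz--Simon inequalities for positive functions near bubbling configurations in bounded domains. All these results use the explicit form and the nondegeneracy of the Talenti bubbles.

The first obstacle to a general theory, singled out in \cite{DSW}, is that \eqref{EL} has many sign-changing solutions \cite{Ding,DMPP}. They have not been classified. Weth \cite{We} proved that their energies stay above $2E_1$ by a definite amount. Nondegeneracy in the sense of \cite{DKM} has been verified only for special families \cite{MW,NP,LS}. So for general $u$ even the most basic quantitative question remains: \emph{which energies can an almost solution have?} Set
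\[\mathcal V(\Lambda,\e)=\{E(u):\ u\in\dot H^1(\R^n),\ \|\nabla u\|_{L^2}\le\Lambda,\ \Gamma(u)\le\e\}.\]
If $n=3,4$, then $E$ is a polynomial, and Simon's inequality \cite{Si} shows that the bubbles have countably many energies. This gives no uniform control when several bubbles form. For the corresponding difficulty for harmonic maps into analytic targets, see \cite{Ru,Yin}. If $n\ge5$, then $E$ has at most three derivatives. Near a bubble it reduces to a function of $d$ variables, where $d$ is the nullity of the bubble. The Morse--Sard theorem then asks for $d$ derivatives, and it fails in general with fewer \cite{Wh}. We know of no earlier argument which excludes, for $n\ge5$, that the energies of the bubbles fill an interval.

Our main result gives a power-law bound for $\mathcal V(\Lambda,\e)$ in all dimensions.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $\Lambda>0$ and $0<\eta\le1$. There are $\theta>0$ and $C$, depending on $n,\Lambda,\eta$, such that for every $\e\in(0,\frac12)$ the set $\mathcal V(\Lambda,\e)$ is covered by finitely many closed intervals $I_j$ with
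\begin{equation}\label{main}
\sum_j|I_j|^\eta\le C\e^\theta.
\end{equation}
In particular, the Lebesgue measure of $\mathcal V(\Lambda,\e)$ is at most a constant times a positive power of $\e$.
\end{theorem}

The bubbles may be degenerate, their nodal sets may be singular, and they may form any mixture of towers and clusters. The same statement holds for the critical equation of $(-\Delta)^s$ whenever $0<s<n/2$; see Theorem \ref{thm:riesz}.

\begin{corollary}\label{cor:PS}
For every $n\ge3$, the levels at which $E$ has a Palais--Smale sequence form a closed set of Hausdorff dimension zero. In particular the energies of the bubbles form a nowhere dense null set, and $E$ is constant on every connected set of bubbles.
\end{corollary}

The method also applies to bounded domains, the original setting of \cite{St}.

\begin{theorem}\label{thm:domain}
Let $D\subset\R^n$, $n\ge3$, be a bounded smooth domain. Let $2<q\le2^*$, let $\lambda\in\R$ not be a Dirichlet eigenvalue of $-\Delta$, and set
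\[E_D(u)=\frac12\int_D(|\nabla u|^2-\lambda u^2)-\frac1q\int_D|u|^q,\qquad u\in H^1_0(D).\]
\begin{enumerate}
\item If $q<2^*$, then for all $\Lambda,\eta>0$ and $\e\in(0,\frac12)$ the values $E_D(u)$ with $\|\nabla u\|_{L^2}\le\Lambda$ and $\|E_D'(u)\|_{H^{-1}}\le\e$ are covered by $C\e^{-\eta}$ intervals of length $\e$. Here $C$ does not depend on $\e$.
\item If $q=2^*$, then the levels at which $E_D$ has a Palais--Smale sequence form a closed set of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

For $\lambda=0$, part (1) shows that bounded parts of the $q$-spectrum of $D$ have Minkowski dimension zero. The $q$-spectrum is the set of critical values of the Dirichlet integral on the unit sphere of $L^q(D)$. Brasco and Franzina \cite{BF} record that it is closed and unbounded, and list its discreteness as an open problem.

We deduce these theorems from an estimate for a class of integral equations. In that class, ``dimension zero'' cannot be replaced by ``countable''.

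\begin{theorem}\label{thm:example}
Let $q>2$ not be an even integer. There is a symmetric kernel $k\in C_c^\infty(\R^n\times\R^n)$ such that $\int|u|^q$ takes uncountably many values on the solutions of $u(x)=\int k(x,y)|u(y)|^{q-2}u(y)\,dy$.
\end{theorem}

Note that $2^*$ fails to be an even integer exactly when $n\ge5$. We stress what is not proved here. Our results concern energies. We do not bound the distance from a sign-changing $u$ to the sums of bubbles, we do not show that \eqref{EL} has finitely many energies below each level, and we do not claim that $\theta$ is optimal. By Theorem \ref{thm:example}, a proof of finiteness for $n\ge5$ would need properties of the Laplacian beyond those used below.

\subsection{Sketch of the proof}
We write \eqref{EL} as $u=Kf(u)$ in $L^q$, with $K=(-\Delta)^{-1}$ and $f(t)=|t|^{p-1}t$. Near any almost solution, a reduction of bounded dimension gives a family $U(\xi)$, $\xi\in\R^d$, which passes close to all nearby almost solutions. This family has only finite smoothness. The key point is that it can nevertheless be approximated, to any accuracy $\e^N$, by piecewise polynomials of bounded degree on only $\e^{-\eta}$ semialgebraic pieces. We call such functions \emph{tame}. Tameness is preserved by $f$ and by integration, and it needs no information on the nodal set, because the pieces adapt to it. Once $U$ is tame, the almost critical points are joined by short paths within $\e^{-\eta}$ sets, and on each set the energy varies by $O(\e)$.

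The difficulty is that $U$ is the limit of an infinite iteration, and each step may raise the number of pieces to a power. We therefore use only iterations which gain a factor $\e^{\beta\eta}$ at each step, so that a bounded number of steps is enough. This is done three times. First we localize in $x$ to cubes of small energy and show that a single function $U(\xi_0)$ is tame. Next we show that the inverse of the linearized operator at $U(\xi_0)$ preserves tameness. Finally we localize in $\xi$ and run Newton's method with this fixed inverse.

These estimates are uniform, and they lose only a power of the largest separation between the bubbles. To prove Theorem \ref{thm:main}, we find a gap among the separations and split $u$ into groups of bubbles. Each group is again an almost solution, and its own separations are much smaller.

The idea of replacing smoothness by semialgebraic approximation in Sard's theorem is due to Yomdin \cite{Y83,Y05,YC}; see \cite{LRT} for polynomial maps in infinite dimensions. Decompositions of semialgebraic sets into logarithmically many good pieces are developed in \cite{BN}. We need only the elementary Lemma \ref{lem:root}, which is in the same spirit. Our dyadic localization is a variant of the wavelet approach to profile decompositions \cite{BCK}. What is new is the tameness of the solution manifold of a non-smooth equation, uniformly under bubbling.

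In Section 2 we derive the main theorems from two estimates, which are proved in Section 3. Section 4 contains the example. Appendix A collects the facts on localized and tame functions, and Appendix B verifies our hypotheses for the kernels in question.

\section{Proof of the main theorem}

From now on $n\ge1$ and $q>2$ are arbitrary. We set $p=q-1$, $q'=q/p$, $a=2n/q$ and $f(t)=|t|^{p-1}t$. The symbol $\|\cdot\|$ denotes the norm of $L^q(\R^n)$, or the operator norm on this space. The letters $C$ and $\beta$ stand for large and small positive constants which depend only on $n$, $q$, the kernel and $\Lambda$, and which may change from line to line. The constants in $\lesssim$ and $O(\cdot)$ may also depend on the auxiliary parameters $\eta,\omega,N,J$, but never on $\e$ or $u$. We always take $\eta\le1$.

A semialgebraic set has \emph{complexity} at most $b$ if it is described by at most $b$ polynomial equations and inequalities of degree at most $b$. A function is \emph{$(M,b)$-simple} if it is a sum of at most $M$ terms $P\one_A$, where $P$ is a polynomial of degree at most $b$ and $A$ has complexity at most $b$.

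\begin{definition}\label{def:tame}
Consider a family of functions $h$ on $\R^m$, each attached to a number $\e\in(0,\frac12)$. The family is \emph{moderate} if, for some exponent $c$, every member satisfies $|h|\le\e^{-c}$ and vanishes for $|x|>\e^{-c}$. It is \emph{tame} if it is moderate and, for all $N,\eta>0$, there is $b$ such that every member is within $b\e^N$ in $L^1$ of a $(b\e^{-\eta},b)$-simple function.
\end{definition}

When we call a function tame, we mean the family obtained by letting $\e$ and all the other data vary. It is enough to check the definition for $\e$ small in terms of $N$ and $\eta$.

Let $D$ be $\R^n$ or a bounded smooth domain. Fix a smooth even function $\chi$ which equals $1$ on $B_1$ and is supported in $B_2$.

\begin{definition}
A symmetric kernel $k$, vanishing outside $D\times D$, is \emph{admissible} if
\begin{enumerate}
\item[(K1)] $|\nabla^jk(x,y)|\le C_j|x-y|^{-a-j}$ for all $j\ge0$ and all $x\ne y$ in $D$;
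\item[(K2)] for each $c\ge1$, the following truncations form a tame family:
\[k_\e(x,y)=k(x,y)\chi(\e^cx)\chi(\e^cy)\big(1-\chi(\e^{-c}(x-y))\big).\]
\end{enumerate}
\end{definition}

The $k_\e$ satisfy (K1) with constants independent of $\e$ and $c$. Riesz kernels and Dirichlet Green functions are admissible by Lemma \ref{lem:kernels}.

Let $K$ be the operator with an admissible kernel $k$, and let $\cI$ be the one with kernel $|x-y|^{-a}$. Both map $L^{q'}$ to $L^q$ by the Hardy--Littlewood--Sobolev inequality. On bounded subsets of $L^q$, the map $u\mapsto f(u)\in L^{q'}$ is Lipschitz, and the map $u\mapsto f'(u)\in L^{q/(p-1)}$ is H\"older continuous with exponent $\alpha=\min(1,p-1)$. Put
\[\cR(u)=u-Kf(u).\]
We say that $u\in L^q$ is an \emph{$\e$-solution} if $\|\cR(u)\|\le\e$, and we call $\|u\|^q$ its \emph{mass}.

For a cube $Q$ with center $x_Q$ and side $\ell_Q$, and with $\gamma=n/(4q)$, define
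\[\|v\|_Q=\|v\|+|Q|^{\frac1{2q}}\|v\|_{L^{2q}}+\ell_Q^{-\gamma}\big\||x-x_Q|^\gamma v\big\|.\]
A bound on $\|v\|_Q$ says that $v$ lives at the position and scale of $Q$. Let $Q_0=[0,1)^n$. The separation of two cubes is
\[R(Q,Q')=\frac{\ell_Q+\ell_{Q'}+|x_Q-x_{Q'}|}{\sqrt{\ell_Q\ell_{Q'}}},\]
which is comparable to the quantity $R_{ij}$ of \cite{DSW}. The triangle inequality gives
\begin{equation}\label{tri}
R(Q,Q'')\le R(Q,Q')R(Q',Q'').
\end{equation}

The next two statements are proved in Section 3.

\begin{lemma}\label{lem:loc}
There is $\nu\le C$ such that, for $\e\ge0$, every $\e$-solution with $\|u\|\le\Lambda$ can be written as
\[u=\sum_{i=1}^\nu v_i+w,\qquad\|w\|\le2\e,\qquad\|v_i\|_{Q_i}\le C,\]
for some cubes $Q_1,\dots,Q_\nu$.
\end{lemma}

\begin{proposition}\label{prop:key}
Let $\eta>0$, $0<\e<\frac12$ and $1\le A\le1/\e$. The masses of the $\e$-solutions with $\|u\|\le\Lambda$ and $\|u\|_{Q_0}\le A$ are covered by $O(A^C\e^{-\eta})$ intervals of length $\e$, uniformly in $A$.
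\end{proposition}

They imply the following form of the main theorem. The case of $(-\Delta)^s$ corresponds to $a=n-2s$.

\begin{theorem}\label{thm:riesz}
Let $D=\R^n$, and let $k$ be a constant multiple of $|x-y|^{-a}$. For each $\Lambda$ and $\eta$ there is $\theta>0$ such that the masses of the $\e$-solutions with $\|u\|\le\Lambda$ are covered by finitely many closed intervals $I_j$ with $\sum|I_j|^\eta\lesssim\e^\theta$.
\end{theorem}

\begin{proof}
Fix $\omega\in(0,\frac12)$, to be chosen below. The masses are bounded, so we may assume that $\e$ is small. Decompose $u$ as in Lemma \ref{lem:loc}.

\emph{Step 1: grouping.} Put $R_j=\e^{-\omega^j}$. For some $0\le j\le\nu^2$, none of the numbers $R(Q_i,Q_l)$ lies in $(R_{j+1},R_j]$. Write $R=R_j$, so that $R_{j+1}=R^\omega$ and $\e\le1/R$. By \eqref{tri}, the condition $R(Q_i,Q_l)\le R^\omega$ is an equivalence relation on the indices. Cubes from different classes have separation larger than $R$. For each class $I$ put $w_I=\sum_{i\in I}v_i$. Then $\|w_I\|\le C$.

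\emph{Step 2: each $w_I$ is an almost solution.} Let $V=(\sum_i|v_i|)^{p-1}$ and
\[W_I=\sum_{i\in I}\big(|v_i|+\cI(V|v_i|)\big).\]
Then $|w_I|+|\cR(w_I)|\le CW_I$. By Lemma \ref{lem:norm}(4), the $i$-th summand has $\|\cdot\|_{Q_i}\le C$. So Lemma \ref{lem:norm}(3) gives $\|\min(W_I,W_{I'})\|\le CR^{-\beta}$ for $I\ne I'$.

Partition $\R^n$ into sets $\Omega_I$ such that $W_I$ is the largest of these functions on $\Omega_I$. Then $\|W_I\one_{\Omega_I^c}\|\le CR^{-\beta}$, and hence $\|w_I-u\one_{\Omega_I}\|\le CR^{-\beta}$. Since $f(u)=\sum_If(u\one_{\Omega_I})$, we obtain
\begin{equation}\label{split}
\Big|\|u\|^q-\sum_I\|w_I\|^q\Big|+\Big\|\sum_I\cR(w_I)\Big\|\le CR^{-\beta}.
\end{equation}
Each $\cR(w_I)$ has norm at most $CR^{-\beta}$ outside $\Omega_I$. Restricting the last sum in \eqref{split} to $\Omega_I$, we conclude that $\|\cR(w_I)\|\le CR^{-\beta}$.

\emph{Step 3: counting.} The maps $v\mapsto\ell^{n/q}v(z+\ell\,\cdot)$ preserve $\|v\|$ and $\|\cR(v)\|$. For each class we use such a map to send one of its cubes to $Q_0$. Then $\|w_I\|_{Q_0}\le CR^{C\omega}$ by Lemma \ref{lem:norm}(1).

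If $\omega$ is small, Proposition \ref{prop:key} applies with $CR^{-\beta}$, $CR^{C\omega}$, $\omega$ in place of $\e$, $A$, $\eta$. It gives $O(R^{C\omega})$ intervals of length $O(R^{-\beta})$ which depend only on $R$ and contain the masses of all the $w_I$. There are at most $\nu$ classes. So by \eqref{split}, $\|u\|^q$ lies in one of $O(R^{C_1\omega})$ intervals of length $O(R^{-\beta})$, where $C_1$ and $\beta$ do not depend on $\omega$.

Choose $\omega\le\beta\eta/(2C_1)$. The $\eta$-th powers of the lengths then add up to $O(R^{-\beta\eta/2})$. Summing over the $\nu^2+1$ values of $j$ gives the result with $\theta=\frac12\beta\eta\,\omega^{\nu^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $q=2^*$ and $K=(-\Delta)^{-1}$, so that $a=n-2$. If $\|\nabla u\|_{L^2}\le\Lambda$ and $\Gamma(u)\le\e$, the Sobolev inequality gives $\|u\|\le C$ and $\|\cR(u)\|\le C\e$. Testing $\Delta u+f(u)$ with $u$ gives $E(u)=\frac1n\|u\|^q+O(\e)$. The intervals constructed above have length $\gtrsim\e$, so enlarging them by $O(\e)$ changes only the constant.
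\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PS}]
Since $E(u)-\frac1q\langle E'(u),u\rangle=\frac1n\|\nabla u\|_{L^2}^2$, the Palais--Smale levels in a bounded interval lie in the closure of $\mathcal V(\Lambda,\e)$ for some $\Lambda$ and all $\e$. Letting $\e\to0$ in \eqref{main}, we see that they have zero $\eta$-dimensional Hausdorff measure for every $\eta$. The set of levels is closed by a diagonal argument. It contains no interval, and the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
Let $K=(-\Delta-\lambda)^{-1}$ with Dirichlet conditions, and extend all functions by zero.

(1) As above, $u$ is an $O(\e)$-solution and $E_D(u)=(\frac12-\frac1q)\|u\|^q+O(\e)$. Each application of $u\mapsto Kf(u)$ moves $u$ by $O(\e)$ in $L^q$ and produces another $O(\e)$-solution. Since $q<2^*$, the usual bootstrap shows that after a fixed number of applications the function is bounded in $L^\infty(D)$. Now Proposition \ref{prop:key} applies with $A\le C$.

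(2) By Lemma \ref{lem:loc} with $\e=0$ and Lemma \ref{lem:norm}(1), every exact solution has $\|u\|_{Q_0}<\infty$. Apply Proposition \ref{prop:key} with $A$ fixed and $\e\to0$. It shows that the critical values of $E_D$ form a countable union of sets of upper Minkowski dimension zero. The same holds for the critical values of $E$, and this property is preserved by finite sums of sets. By \cite{St}, every Palais--Smale level of $E_D$ is a critical value of $E_D$ plus a finite sum of energies of bubbles. So the set of levels has Hausdorff dimension zero. It is closed by a diagonal argument.
\end{proof}

\section{Approximation of almost solutions}

\subsection{Localization}
Choose $0\le\psi\in C_c^\infty((\frac14,1))$ with $\sum_{j\in\mathbb Z}\psi(2^js)=1$ for $s>0$. For each dyadic cube $Q$, let $K_Q$ be the operator with kernel
\[k_Q(x,y)=\one_Q(x)\,\psi(|x-y|/\ell_Q)\,k(x,y).\]
Then $K=\sum_QK_Q$. Put $b_Q(h)=|Q|^{-1/q}\int_{3Q}|h|$ and $m_Q(u)=b_Q(|u|^p)$. By (K1),
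\begin{equation}\label{KQ}
|K_Qh|+\ell_Q|\nabla K_Qh|\le C|Q|^{-1/q}b_Q(h)\quad\text{in the interior of }Q\cap D,
\end{equation}
and $K_Qh$ vanishes outside $Q\cap D$.

We use the classical embedding
\begin{equation}\label{carleson}
\sum_Qb_Q(h)^r\le C_r\|h\|_{L^{q'}}^r\qquad(r>q').
\end{equation}
It follows from Hedberg's argument \cite{He}. Indeed, let $\|h\|_{L^{q'}}=1$, and let $Mh$ be the maximal function. For $x\in Q$ we have $b_Q(h)\le C\min\{1,|Q|^{1/q'}Mh(x)\}$. Hence $\sum_{Q\ni x}b_Q(h)^r/|Q|\le C_r(Mh(x))^{q'}$, and we integrate in $x$. Since $q'<2$, duality and \eqref{carleson} give
\begin{equation}\label{synth}
\Big\|\sum_Qc_Q|Q|^{-1/q}\one_Q\Big\|\le C\Big(\sum_Qc_Q^2\Big)^{1/2}.
\end{equation}

To a finite family of dyadic cubes we associate a projection $\Pi$. It averages a function over each atom of the algebra generated by the cubes, and it sets the function to zero outside their union. It is self-adjoint, and it is a contraction on every $L^r$. Each atom is one of the cubes with some smaller disjoint ones removed, so its volume is at least that of the smallest cube.

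\begin{lemma}\label{lem:dyadic}
Let $k$ satisfy \textup{(K1)}, and let $\|u\|\le\Lambda$, $V=|u|^{p-1}$ and $0<t<1$. Let $\cH$ be the set of dyadic cubes with $m_Q(u)>t$ and $k_Q\not\equiv0$. Then
\[\#\cH\le Ct^{-2},\qquad\Big\|\sum_{Q\notin\cH}K_QV\Big\|\le Ct^\beta.\]
Moreover, divide each $Q\in\cH$ into dyadic cubes of side comparable to $t^{3q}\ell_Q$, and let $\Pi$ be the projection associated with all these cubes. Then $\|(I-\Pi)KV\|\le Ct^\beta$.
\end{lemma}

\begin{proof}
The bound on $\#\cH$ follows from \eqref{carleson} with $r=2$. With an exponent $r\in(q',2)$, the same inequality gives $\sum_{m_Q(u)\le t}m_Q(u)^2\le Ct^{2-r}$. H\"older's inequality gives $b_Q(V\varphi)\le m_Q(u)^{1-1/p}m_Q(\varphi)^{1/p}$. So by \eqref{KQ}, \eqref{synth} and \eqref{carleson},
\[\Big\|\sum_{Q\notin\cH}K_Q(V\varphi)\Big\|\le C\Big(\sum_{m_Q(u)\le t}m_Q(u)^2\Big)^{\frac{p-1}{2p}}\Big(\sum_Qm_Q(\varphi)^2\Big)^{\frac1{2p}}\le Ct^\beta\|\varphi\|.\]
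Now let $Q\in\cH$. On the small cubes contained in $D$ we use the gradient bound in \eqref{KQ}. The small cubes that meet $\partial D$ have total volume at most $Ct^{3q}|Q|$. Hence $K_Q(V\varphi)$ is within $Ct^3\|\varphi\|$ of the range of $\Pi$. Sum over $\cH$ and use $\|I-\Pi\|\le2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
Use Lemma \ref{lem:dyadic}, and put $S=\sum_{Q\notin\cH}K_QV$. Then
\[(I-S)u=\sum_{Q\in\cH}K_Qf(u)+\cR(u).\]
Since $|S\varphi|\le C\cI(V|\varphi|)$, Lemma \ref{lem:norm}(4) bounds $S$ on $L^{4q}$ and on $L^q(|x-z|^{2\gamma q}dx)$, uniformly in $z$ and $t$. Interpolate these bounds with $\|S\|\le Ct^\beta$, using the Riesz--Thorin theorem and its version with change of measure \cite{SW2}. For a fixed small $t$, we find that $S$ has norm at most $\frac12$ on $L^q$ and with respect to every $\|\cdot\|_Q$. By \eqref{KQ}, $\|K_Qf(u)\|_Q\le C$. We take the functions $(I-S)^{-1}K_Qf(u)$, $Q\in\cH$, as the $v_i$, adding zero functions if necessary, and $w=(I-S)^{-1}\cR(u)$.
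\end{proof}

Proposition \ref{prop:key} will follow from a uniform local statement.

\begin{proposition}\label{prop:local}
There is $\delta>0$, depending only on $n,q,D,\Lambda$ and the constants in \textup{(K1)}, with the following property. Fix $c$ and $\eta$, and replace $k$ by $k_\e$. If $u_*$ is a $2\e$-solution with $\|u_*\|\le\Lambda$, then the masses of the $2\e$-solutions with $\|u-u_*\|\le\delta$ are covered by $O(\e^{-\eta})$ intervals of length $\e$, uniformly in $u_*$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $X$ be the set of functions in the statement. We may assume that $\e$ is small. For $u\in X$, let $u^R$ be the truncation of Lemma \ref{lem:norm}(2) relative to $Q_0$. It is bounded by $R$, it is supported in $B(x_{Q_0},R)$, and $\|u-u^R\|\le CA^2R^{-\beta}$.

First take $R=\e^{-C}$ with $\|u-u^R\|\le\e^2$, and let $K_\e$ be the operator with kernel $k_\e$. For large $c$,
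\[|(K-K_\e)f(u^R)|\le CR^p\e^{c(n-a)}\one_{\{|x|\le3R\}}+CR^{p+n}|x|^{-a}\one_{\{|x|\ge\e^{-c}\}}.\]
We have $a<n$ and $aq=2n$. So we can fix $c$ such that every $u\in X$ is a $2\e$-solution for $k_\e$. By Proposition \ref{prop:local}, it remains to cover $X$ by $CA^C$ balls of radius $\delta/2$.

Apply Lemma \ref{lem:dyadic} to $k$ and $u$, with $t$ fixed so small that
\[\|u-\Pi u\|\le\|(I-\Pi)Kf(u)\|+2\e\le\delta/4.\]
Now take $R=CA^C$ such that $m_Q(u-u^R)\le C\|u-u^R\|^p\le t/2$ for all $Q$. If $Q\in\cH$, then $m_Q(u^R)\ge t/2$. Hence $3Q$ meets $B(x_{Q_0},R)$, and $R^p|Q|^{-1/q}\min(|Q|,R^n)\ge t/C$. Only $CR^C$ dyadic cubes have these properties. Since $\#\cH\le C$, there are at most $CA^C$ possibilities for $\cH$, and hence for $\Pi$. For each of them, $\Pi u$ lies in a ball of radius $\Lambda$ in a space of dimension at most $C$. Such a ball is covered by $C$ balls of radius $\delta/4$.
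\end{proof}

\subsection{Tameness of the reduced problem}
The rest of this section proves Proposition \ref{prop:local}. We now write $K$ for the operator with kernel $k_\e$, and we assume that $\e$ is small. The constants $C$ may depend on $c$, except in the choice of $\delta$. We use the following rules, which are proved in Appendix A.

\begin{lemma}\label{lem:calc}\leavevmode
\begin{enumerate}
\item Suppose that a family is moderate, and that for all $N,\eta$ its members are within $O(\e^N)$ in $L^1$ of sums of $O(\e^{-\eta})$ members of one tame family, which may depend on $N,\eta$. Then the family is tame.
\item Sums and products of two tame functions are tame. The factors of a product may depend on different groups of variables. If $h$ is tame and $s>0$, then $|h|^s$ and $|h|^s\operatorname{sgn}h$ are tame.
\item Let $Q\subset B(0,\e^{-C})$ be a cube, and let $|\nabla^j\varphi|\le C_j\e^{-C}\ell_Q^{-j}$ on $Q$ for all $j$. Then $\varphi\one_Q$ is tame. The indicator function of a fixed bounded smooth domain is tame.
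\item If $h(x,y)$ is tame, then so is $\int h(x,y)\,dy$.
\end{enumerate}
\end{lemma}

If $k_Q\not\equiv0$, then $\e^C\le\ell_Q$ and $Q\subset B(0,\e^{-C})$. So for $t\ge\e$, the cubes produced by Lemma \ref{lem:dyadic} obey bounds of the same form.

Apply Lemma \ref{lem:dyadic} to $u_*$, with $t$ fixed so small that $\|(I-\Pi)Kf'(u_*)\|\le\frac14$. Put
\[T(u)=(I-\Pi)Kf(u).\]
There is a fixed $\delta_1>0$ such that $\|T'(u)\|\le\frac12$ for $\|u-u_*\|\le\delta_1$. The range of $\Pi$ has dimension $d\le d_0$, with $d_0$ fixed. We identify it with $\R^d$, using as a basis the indicator functions of the atoms, normalized in $L^q$. Let $\delta=\delta_1/(4d_0)$, and let $\sC\subset\R^d$ be the cube with center $\Pi u_*$ and side $2\delta$. The numbers $d_0$ and $\delta$ do not depend on $c$.

Every $u$ satisfies $u=\Pi u+T(u)+(I-\Pi)\cR(u)$. Taking $u=u_*$, we see that for $\xi\in\sC$ the map $u\mapsto\xi+T(u)$ is a contraction of the ball $\{\|u-u_*\|\le\delta_1\}$. Its fixed point
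\[U(\xi)=\xi+T(U(\xi))\]
is Lipschitz in $\xi$. If $u$ is a $2\e$-solution with $\|u-u_*\|\le\delta$, the same identity gives
\begin{equation}\label{close}
\Pi u\in\sC,\qquad\|u-U(\Pi u)\|\le8\e.
\end{equation}
If $d=0$, this already proves Proposition \ref{prop:local}. So we assume $d\ge1$. By (K2) and Lemma \ref{lem:calc}, the operators $K$, $\Pi$ and $T$ preserve tameness, also when they act in $x$ on functions of $(\xi,x)$.

\begin{lemma}\label{lem:center}
The functions $u_0=U(\xi_0)$, $\xi_0\in\sC$, form a tame family on $\R^n$.
\end{lemma}

\begin{proof}
We have $u_0=h+Kf(u_0)$, where $h=\xi_0-\Pi Kf(u_0)$ is a bounded element of the range of $\Pi$. Thus $h$ is tame and $u_0$ is moderate.

Fix $\eta$ and a large integer $J$, and put $\tau=\e^\eta$. Call a dyadic cube $Q$ \emph{light} if $\int_{(J+1)Q}|u_0|^q\le\tau$. Cover the support of $u_0$ by $2^n$ dyadic cubes of side at most $\e^{-C}$. Subdivide every cube which is not light, and repeat. Each generation contains $O(1/\tau)$ cubes that are not light. Since $|u_0|\le\e^{-C}$, the process stops after $O(\log(1/\e))$ generations. We obtain a partition into $O(\e^{-2\eta})$ light cubes.

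For such a cube, let $Q^j=(j+1)Q$ for $0\le j\le J$, and put
\[H_j=K\big(\one_{(Q^{j+1})^c}f(u_0)\big)\qquad(j<J).\]
By (K1), $|\nabla^iH_j|\lesssim\ell_Q^{-n/q-i}$ on $D\cap(j+\frac32)Q$ for each $i$. So $\one_{Q^j}H_j$ is tame by Lemma \ref{lem:calc}(3). If $D$ is bounded, we first cut $H_j$ off and extend it across $\partial D$ by Stein's extension operator \cite{Ste}, and at the end we multiply by $\one_D$.

Define $v_J=0$ and
\[v_j=\one_{Q^j}\big(h+H_j+Kf(v_{j+1})\big),\qquad j=J-1,\dots,0.\]
For fixed $J$ and $\eta$, the functions $v_0$ form a tame family. Let $e_j=\|\one_{Q^j}u_0-v_j\|$, so that $e_J\le\tau^{1/q}$. We have
\[\one_{Q^j}u_0-v_j=\one_{Q^j}K\big(f(\one_{Q^{j+1}}u_0)-f(v_{j+1})\big).\]
By downward induction, $e_j\le C\tau^{(p-1)/q}e_{j+1}$. Thus $u_0$ is within $O(\e^{\beta\eta J-C})$ in $L^1$ of the sum of the $O(\e^{-2\eta})$ functions $v_0$. Take $J$ large and apply Lemma \ref{lem:calc}(1).
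\end{proof}

Let $L=T'(u_0)=(I-\Pi)Kf'(u_0)$ and $G=(I-L)^{-1}$, so that $\|G\|\le2$. By Lemma \ref{lem:center}, $f'(u_0)$ is tame. Hence $L$ and its adjoint $L^*$ preserve tameness.

\begin{lemma}\label{lem:inverse}
If $\varphi(\xi,x)$ is tame, then so is $G\varphi$, where $G$ acts in the variable $x$.
\end{lemma}

\begin{proof}
Here $C$ may also depend on the exponent in the moderateness of $\varphi$. The identity $G\varphi=\varphi+LG\varphi$ shows that $G\varphi$ is moderate.

Apply Lemma \ref{lem:dyadic} to $u_0$ with $t=\e^\eta$. We get a projection $P$, associated with $O(\e^{-C\eta})$ cubes $Q_i$, such that $F=(I-\Pi)PKf'(u_0)$ satisfies $\|L-F\|\le C\e^{\beta\eta}$. Since $K$ is symmetric,
\begin{equation}\label{rank}
F\varphi=\sum_{i,j}c_{ij}\,g_i\int h_j\varphi,\qquad g_i=(I-\Pi)\one_{Q_i},\quad h_j=f'(u_0)K\one_{Q_j},
\end{equation}
with $|c_{ij}|\lesssim\e^{-C}$. The $g_i$ and $h_j$ are tame. If $\|B\|\lesssim1$, then $FBF$ also has the form \eqref{rank}, with the same $g_i$, $h_j$ and other coefficients $|c_{ij}|\lesssim\e^{-C}$.

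Put $S=L-F$. From $(I-S)G=I+FG$ and $G(I-S)=I+GF$ we get
\[G=(I-S)^{-1}+(I-S)^{-1}(F+FGF)(I-S)^{-1}.\]
Replace $(I-S)^{-1}$ by $\sum_{l<J}(L-F)^l$. The error has norm $O(\e^{\beta\eta J})$. On expanding, we obtain $O(1)$ operators of the forms
\[L^l,\qquad L^lFL^m,\qquad L^lFBFL^m,\qquad\text{with } l,m\le J \text{ and } \|B\|\lesssim1.\]
So, up to an error $O(\e^{\beta\eta J-C})$ in $L^1(\R^{d+n})$, the function $G\varphi$ is a sum of $O(\e^{-C\eta})$ functions of the forms
\[L^l\varphi\qquad\text{and}\qquad c_{ij}\,(L^lg_i)(x)\int\big((L^*)^mh_j\big)(y)\,\varphi(\xi,y)\,dy.\]
For fixed $J$ and $\eta$ these form a tame family. The exponent $C$ does not depend on $J$ or $\eta$, so Lemma \ref{lem:calc}(1) applies.
\end{proof}

\begin{lemma}\label{lem:U}
The function $\one_\sC(\xi)\,U(\xi)(x)$ is tame on $\R^{d+n}$.
\end{lemma}

\begin{proof}
It is moderate by the fixed point equation. Divide $\sC$ into $O(\e^{-d\eta})$ cubes of side at most $\e^\eta$. On such a cube, with center $\xi_0$, start from $u_0=U(\xi_0)$ and define
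\[u_{j+1}=u_j-G\big(u_j-\xi-T(u_j)\big).\]
By Lemmas \ref{lem:center} and \ref{lem:inverse}, for each fixed $j$ the functions $u_j(\xi,x)$, multiplied by the indicator function of the cube, form a tame family. With $U=U(\xi)$, we have $\|u_0-U\|\le C\e^\eta$ and
\[u_{j+1}-U=G\big(T(u_j)-T(U)-T'(u_0)(u_j-U)\big).\]
Since $T'$ is $\alpha$-H\"older continuous, induction gives $\|u_{j+1}-U\|\le C\e^{\alpha\eta}\|u_j-U\|$. After $J$ steps the error in $L^1$ is $O(\e^{\alpha\eta J-C})$. Take $J$ large and apply Lemma \ref{lem:calc}(1).
\end{proof}

\subsection{Counting the almost critical values}
We use the facts (S1)--(S3) on semialgebraic sets, which are stated in Appendix A.

\begin{proof}[Proof of Proposition \ref{prop:local}]
The functional
\[\cJ(u)=\frac1{q'}\|u\|^q-\frac12\int f(u)Kf(u)\]
is of class $C^1$ on $L^q$, and
\begin{equation}\label{J}
\cJ'(u)\varphi=\int f'(u)\,\varphi\,\cR(u),\qquad\cJ(u)=\Big(\frac12-\frac1q\Big)\|u\|^q+\frac12\int f(u)\cR(u).
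\end{equation}
Let $r(\xi)=\|\cR(U(\xi))\|$ and $e(\xi)=\cJ(U(\xi))$. Both functions are Lipschitz on $\sC$. By \eqref{close} and \eqref{J}, it suffices to cover $e(Y)$ by $O(\e^{-\eta})$ intervals of length $O(\e)$, where $Y=\{r\le C_1\e\}$ for a fixed $C_1$. On the $\e$-neighborhood of $Y$ in $\sC$ we have $r\le C_2\e$.

By Lemmas \ref{lem:U} and \ref{lem:calc}, the function $\one_\sC r^q$ is tame. Use (S2) and Chebyshev's inequality. We find a partition of $\sC$ into $O(\e^{-\eta})$ sets $A_i$ of bounded complexity, polynomials $P_i$ of bounded degree, and a set $Z$ such that
\[|r^q-P_i|\le\e^q\ \text{ on }A_i\setminus Z,\qquad|Z|\lesssim\e^{d(d+2)+1}.\]
Put
\[S_i=\{\xi\in A_i:\ P_i(\xi)\le(C_2^q+1)\e^q\},\qquad S_i^\circ=\{\xi:\ B(\xi,\e^{d+2})\subset S_i\}.\]
These sets have bounded complexity by (S1). A ball of radius $\e^{d+2}$ is not contained in $Z$, and $r$ is Lipschitz. Hence $r\le C\e$ on each $S_i^\circ$.

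By (S3), $\sum_i|S_i\setminus S_i^\circ|\lesssim\e^{d+2-\eta}$. For $\xi\in Y$, the set $B(\xi,\e)\cap\sC$ has volume $\gtrsim\e^d$ and is contained in $Z\cup\bigcup_iS_i$. It therefore meets some $S_i^\circ$. So $e(Y)$ lies within $O(\e)$ of $\bigcup_ie(S_i^\circ)$.

Again by (S3), each $S_i^\circ$ has $O(1)$ connected components, and two points of a component are joined in it by an arc of length $O(1)$. The image of this arc under $U$ has length $O(1)$ in $L^q$, and $\|\cJ'\|\lesssim\e$ along it by \eqref{J}. Thus $e$ oscillates by $O(\e)$ on each component. There are $O(\e^{-\eta})$ components in total.
\end{proof}

\section{Sharp example}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $k(x,y)=w(x)w(y)\cos(x_1-y_1)$ with $0\le w\in C_c^\infty(\R^n)$, and put
\[F(\vartheta)=\int w^q|\cos(x_1-\vartheta)|^q\,dx.\]
For $u=t\,w\cos(x_1-\vartheta)$ with $t>0$, the addition formula for the cosine gives
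\[Kf(u)=t^pw\Big(F(\vartheta)\cos(x_1-\vartheta)+\frac1qF'(\vartheta)\sin(x_1-\vartheta)\Big).\]
So each critical point $\vartheta$ of $F$ yields a solution with $t^{q-2}F(\vartheta)=1$. Its mass is $F(\vartheta)^{-2/(q-2)}$. It remains to choose $w$ such that $F$ has uncountably many critical values.

The Fourier coefficients of the $\pi$-periodic function $|\cos s|^q$ are the generalized binomial coefficients $2^{-q}\binom{q}{q/2+j}$, $j\in\mathbb Z$. As $q/2$ is not an integer, none of them vanishes, and their moduli are comparable to $(1+|j|)^{-q-1}$. Hence convolution with $|\cos s|^q$ is a bijection of the smooth $\pi$-periodic functions.

Take a smooth $\pi$-periodic function $g$ such that, on some interval, $g'\ge0$ and $g'$ vanishes exactly on a Cantor set. Then $g$ has uncountably many critical values. For small $\kappa>0$, there is a smooth positive $\pi$-periodic function $\rho$ with
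\[\int_0^\pi|\cos(s-\vartheta)|^q\rho(s)\,ds=1+\kappa g(\vartheta).\]
Let $w_0(x)=\exp(-1/(4-|x|^2))$ for $|x|<2$, and $w_0=0$ elsewhere. The image of the measure $w_0^q\,dx$ under $x\mapsto x_1\bmod\pi$ has a smooth positive density $\mu$. With $w=w_0\,(\rho(x_1)/\mu(x_1))^{1/q}$ we get $F=1+\kappa g$.
\end{proof}

This kernel is admissible, and the solutions found are bounded in $\|\cdot\|_{Q_0}$. So Proposition \ref{prop:key} is false with $\eta=0$.

\appendix
\section{Some useful estimates}

\begin{lemma}\label{lem:norm}
Let $Q,Q'$ be cubes.
\begin{enumerate}
\item $\|v\|_{Q'}\le CR(Q,Q')^C\|v\|_Q$.
\item For $R\ge1$, let $v^R$ equal $v$ where $|x-x_Q|\le R\ell_Q$ and $|v|\le R|Q|^{-1/q}$, and let it be zero elsewhere. Then $\|v-v^R\|\le C(1+\|v\|_Q)^2R^{-\beta}$.
\item If $\|v\|_Q+\|v'\|_{Q'}\le C$, then $\|\min(|v|,|v'|)\|\le CR(Q,Q')^{-\beta}$.
\item The operator $\varphi\mapsto\cI(V\varphi)$ has norm at most $C\|V\|_{L^{q/(p-1)}}$ on $L^r$ for $q\le r\le4q$, and on $L^q(|x-z|^{\sigma q}dx)$ for $0\le\sigma\le2\gamma$ and $z\in\R^n$.
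\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\ell_Q/\ell_{Q'}$, $\ell_{Q'}/\ell_Q$ and $|x_Q-x_{Q'}|/\ell_{Q'}$ are all at most $R(Q,Q')^2$. Part (2) is Chebyshev's inequality.

For (3), let $\ell_Q\le\ell_{Q'}$, and truncate both functions as in (2) at a level $R$. If the supports of the truncations meet, then $R(Q,Q')\le4R(\ell_{Q'}/\ell_Q)^{1/2}$. The minimum of their moduli therefore has norm at most
\[CR^{1+n/q}(\ell_Q/\ell_{Q'})^{n/q}\le CR^{1+3n/q}R(Q,Q')^{-2n/q}.\]
Take $R$ to be a small power of $R(Q,Q')$.

Part (4) follows from H\"older's inequality together with two classical results. These are the Hardy--Littlewood--Sobolev inequality and the inequality $\||x|^\sigma\cI h\|\le C\||x|^\sigma h\|_{L^{q'}}$ of Stein and Weiss \cite{SW1}, which holds for $|\sigma|<n/q$.
\end{proof}

We need four standard facts about subsets of $\R^m$. The bounds in them depend only on $m$ and on the complexity of the data.
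\begin{enumerate}
\item[(S1)] A set defined from boundedly many sets of bounded complexity by a fixed first-order formula has bounded complexity (Tarski--Seidenberg \cite{BPR}).
\item[(S2)] Given $M$ sets of bounded complexity, $\R^m$ has a partition into $O(M^{c_m})$ sets of bounded complexity such that each given set is a union of parts. The exponent $c_m$ depends only on $m$. This follows from cylindrical decomposition \cite{BPR}; see also \cite{CEGS}.
\item[(S3)] A set of bounded complexity in a fixed ball has $O(1)$ connected components. Two points of one component are joined in it by an arc of length $O(1)$ \cite[Chapter 4]{YC}. The points within distance $t\le1$ of the boundary of the set have volume $O(t)$ \cite{Wo}.
\item[(S4)] If $P$ has degree at most $b$ and a coefficient of modulus one, then the set $\{x\in[0,1]^m:|P(x)|<s\}$ has volume $O(s^{1/b})$ \cite{BG}.
\end{enumerate}

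By (S2), the pieces of the simple function in Definition \ref{def:tame} may be taken disjoint. We may then set it to zero outside $B(0,\e^{-c})$ and wherever its modulus exceeds $2\e^{-c}$. This does not increase the error. We always use approximations of this form.

\begin{proof}[Proof of Lemma \ref{lem:calc}(1)--(3)]
Part (1) and the statement on sums follow from the definition. For a product we multiply the approximations. The numbers of pieces multiply, and the errors grow by a fixed power of $1/\e$.

Let $g(t)$ be $|t|^s$ or $|t|^s\operatorname{sgn}t$, and let $|t|\le2\e^{-c}$. Replace $g$ by zero for $|t|<\e^{N/s}$. Elsewhere replace it by its Taylor polynomials of a fixed high order on a geometric mesh of ratio $1+\e^{\eta/2}$. This gives a piecewise polynomial $\tilde g$ with $O(\e^{-\eta})$ pieces and $|g-\tilde g|\lesssim\e^N$. If $\tilde h$ approximates $h$, then $\tilde g\circ\tilde h$ is simple. It approximates $g\circ h$, because $g$ is H\"older continuous on this range with constant a fixed power of $1/\e$.

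For (3), divide $Q$ into cubes of side at most $\e^{\eta/m}\ell_Q$ and use Taylor's formula. For a smooth domain, replace the boundary in each small cube by the graph of a Taylor polynomial.
\end{proof}

\begin{lemma}\label{lem:root}
A moderate family of semialgebraic functions whose graphs have bounded complexity is tame.
\end{lemma}

\begin{proof}
After rescaling by powers of $\e$, the functions have the form $\varphi\one_A$ with $A\subset[0,1]^m$ and $|\varphi|\lesssim1$. The graph has empty interior. So $P(x,\varphi(x))=0$ on $A$ for a nonzero polynomial $P(x,y)$ of bounded degree, and we normalize its largest coefficient to have modulus one. We argue by induction on $l=\deg_yP$. If $l=0$, then $A$ is a null set.

Let $l\ge1$, and fix $N$ and $\eta$. By (S4), after discarding a set of measure $O(\e^N)$, we may assume that some coefficient of $P(x,\cdot)$ has modulus at least $\e^{N'}$, with $N'$ fixed. Consider the polynomial $P_y$, and also $P_{yy}$ if $l\ge2$. We discard the null set of those $x$ for which one of them vanishes identically in $y$.

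Let $s(x)$ be the minimum of $1$ and the distance from $\varphi(x)$ to the real zeros of these polynomials in $y$. If $s(x)<1$, let $\zeta(x)$ be the smallest zero at this distance. Otherwise put $\zeta(x)=0$. By (S1) and the induction hypothesis, $\zeta$ is tame. On the set where $s<\e^N$, we approximate $\varphi$ by $\zeta$.

Suppose now that $s\ge\e^N$, and let $\Delta=(\varphi-s,\varphi+s)$. On $\Delta$, the function $P_y(x,\cdot)$ is monotone and has no zero. So $|P_y(x,\varphi)|$ is at least the integral of $|P_{yy}|$ over one half of $\Delta$. All norms on polynomials of bounded degree are equivalent, and therefore
\begin{equation}\label{cond}
s\sup_\Delta|P_{yy}(x,\cdot)|\lesssim|P_y(x,\varphi)|.
\end{equation}
It follows that $\sup_\Delta|P(x,\cdot)|\lesssim s|P_y(x,\varphi)|$. Hence $\e^{N'+Nl}\lesssim|P_y(x,\varphi)|\lesssim1$.

Put $\tau=\e^{\eta/3}$. We place geometric meshes on the values of $\varphi-\zeta$ and of $P_y(x,\varphi)$. Where $s=1$, we use a uniform mesh for $\varphi$ instead. This cuts the remaining set into $O(\tau^{-2}\log^2(1/\e))$ pieces of bounded complexity. On each piece there are constants $t_0$ and $t_1\ne0$ with
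\[|\varphi-\zeta-t_0|\le\tau s,\qquad|P_y(x,\varphi)-t_1|\le\tau|t_1|.\]
Define $g_0=\zeta+t_0$ and $g_{j+1}=g_j-P(x,g_j)/t_1$. By \eqref{cond} and the mean value theorem, $|g_{j+1}-\varphi|\lesssim\tau|g_j-\varphi|$. Thus $|g_J-\varphi|\lesssim\e^N$ for a fixed $J$. The function $g_J$ is a polynomial in $x$ and $\zeta$ of bounded degree, and its coefficients are bounded by a fixed power of $1/\e$. So its restrictions to the pieces form a tame family by Lemma \ref{lem:calc}(2). We conclude by Lemma \ref{lem:calc}(1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:calc}(4)]
We may assume that $y\in\R$. Let $P\one_A$ be one term of an approximation of $h$. Each fiber of $A$ is a union of boundedly many intervals. So $\int P\one_A\,dy$ is a sum of values of a polynomial at their endpoints. It is moderate, and by (S1) it is semialgebraic of bounded complexity. Apply Lemma \ref{lem:root} and Lemma \ref{lem:calc}(1).
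\end{proof}

\section{Kernels required in Section 2}

\begin{lemma}\label{lem:kernels}
The following kernels are admissible: constant multiples of $|x-y|^{-a}$ on $\R^n$; symmetric kernels in $C_c^\infty(\R^n\times\R^n)$; and the Dirichlet Green function of $-\Delta-\lambda$ in the setting of Theorem \ref{thm:domain}.
\end{lemma}

\begin{proof}
Tameness is invariant under fixed linear changes of variables, so the cut-offs in (K2) cause no difficulty. The function $|z|^{-a}(1-\chi(\e^{-c}z))$, restricted to a cube of side $O(\e^{-c})$ about the origin, is a sum of $O(\log(1/\e))$ functions as in Lemma \ref{lem:calc}(3). This settles the first case. The second follows directly from Lemma \ref{lem:calc}(3).

Let $k$ be the Green function, and let $\cG=(-\Delta-\lambda)^{-1}$. Since $a\ge n-2$, condition (K1) follows from the classical bounds $|\nabla^jk|\le C_j|x-y|^{2-n-j}$ of \cite{Kr}.

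\emph{Step 1: tangential derivatives.} Let $X_1,\dots,X_j$ be smooth vector fields on $\overline D$ which are tangent to $\partial D$, and let each act on $x$ and $y$ simultaneously. We claim that $k'=X_1\cdots X_jk$ satisfies
\begin{equation}\label{conormal}
|\nabla^ik'(x,y)|\lesssim|x-y|^{-n-i}\qquad(i\ge0),
\end{equation}
with constants depending on $i$ and on the fields.

A tangent field $X$ preserves the Dirichlet condition. So $[X,\cG]=\cG[-\Delta,X]\cG$, and this operator has kernel $(X_x+X_y+\operatorname{div}X(y))k$. By induction, $k'$ is the kernel, off the diagonal, of a finite sum of operators $\cG A_1\cG\cdots A_l\cG\,m$. Here the $A_i$ are smooth differential operators of order at most two, and $m$ is a smooth multiplier. These operators are bounded on $L^2(D)$.

Let $\ell=|x_0-y_0|$, and let $h$ be supported in $B(y_0,\ell/4)$. Apply local elliptic regularity up to the boundary to each factor $\cG$ in turn, on shrinking balls about $x_0$. On $D\cap B(x_0,\ell/4)$, this bounds the $i$-th derivatives of the image of $h$ by $O(\ell^{-n/2-i}\|h\|_{L^2})$. So $\nabla_x^ik'$ has $L^2$ norm $O(\ell^{-i})$ on the product of the two balls, for every $i$. The same holds for $\nabla_y^ik'$, because $k'$ is symmetric. Interpolation and the Sobolev embedding give \eqref{conormal}.

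\emph{Step 2: tameness.} At a fixed distance from the diagonal, $k$ is a smooth function times $\one_D(x)\one_D(y)$, and so it is tame there. Near the diagonal we work in finitely many cubes in which, after permuting and reflecting the coordinates, $D=\{x_n>g(x')\}$ with $g$ smooth. For an interior cube we take $g$ constant. Use the variables
\[x',\qquad s=x_n-g(x'),\qquad z=\big(y'-x',\ y_n-g(y')-s\big).\]
The fields $\partial_i+(\partial_ig)\partial_n$, $i<n$, and $s\partial_n$ are tangent to $\partial D$. Acting on $x$ and $y$ together, they become $\partial_{x_i}$ and $s\partial_s+z_n\partial_{z_n}$. So \eqref{conormal} gives, for all multi-indices $\mu,\mu'$ and all $j$,
\[|\partial_{x'}^\mu(s\partial_s)^j\partial_z^{\mu'}k|\lesssim|z|^{-n-|\mu'|}\]
on the convex set $\{s>0,\ s+z_n>0\}$.

Only the region $|z|\gtrsim\e^c$ matters, and we may discard the set where $s$ is less than a large power of $\e$. Cut the rest into $O(\e^{-2n\eta}\log^2(1/\e))$ boxes, whose sides are comparable to $\e^\eta$, $\e^\eta s$ and $\e^\eta|z|$ in the three groups of variables. Taylor's formula on each box gives a simple approximation, in the new variables, to any accuracy $\e^N$.

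Finally, replace $g$ by its Taylor polynomials of order $J$ on cubes of side $\e^\eta$. The change of variables becomes piecewise polynomial. It still preserves volume, and it moves points by $O(\e^{\eta J})$. By (K1), the resulting error in $L^1$ is $O(\e^{\eta J-C})$, where $C$ may depend on $c$. Taking $J$ large, we obtain the required simple approximation in the variables $(x,y)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCK} H. Bahouri, A. Cohen, G. Koch, A general wavelet-based profile decomposition in the critical embedding of function spaces, \emph{Confluentes Math.} 3 (2011).
\bibitem{BPR} S. Basu, R. Pollack, M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
\bibitem{BN} G. Binyamini, D. Novikov, Complex cellular structures, \emph{Ann. of Math.} 190 (2019).
\bibitem{BF} L. Brasco, G. Franzina, An overview on constrained critical points of Dirichlet integrals, arXiv:1907.00882.
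\bibitem{BG} Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR-Izv.} 7 (1973).
\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{CEGS} B. Chazelle, H. Edelsbrunner, L. Guibas, M. Sharir, A singly exponential stratification scheme for real semi-algebraic varieties and its applications, \emph{Theoret. Comput. Sci.} 84 (1991).
\bibitem{CKW} H. Chen, S. Kim, J. Wei, Sharp quantitative stability estimates for critical points of fractional Sobolev inequalities, \emph{Int. Math. Res. Not.} (2025).
\bibitem{CFM} G. Ciraolo, A. Figalli, F. Maggi, A quantitative analysis of metrics on $\R^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows, \emph{Int. Math. Res. Not.} (2018).
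\bibitem{DMPP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, Large energy entire solutions for the Yamabe equation, \emph{J. Differential Equations} 251 (2011).
\bibitem{DSW} B. Deng, L. Sun, J. Wei, Sharp quantitative estimates of Struwe's decomposition, arXiv:2103.15360.
\bibitem{Ding} W. Ding, On a conformally invariant elliptic equation on $\R^n$, \emph{Comm. Math. Phys.} 107 (1986).
\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Solutions of the focusing nonradial critical wave equation with the compactness property, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 15 (2016).
\bibitem{FG} A. Figalli, F. Glaudo, On the sharp stability of critical points of the Sobolev inequality, \emph{Arch. Ration. Mech. Anal.} 237 (2020).
\bibitem{He} L. I. Hedberg, On certain convolution inequalities, \emph{Proc. Amer. Math. Soc.} 36 (1972).
\bibitem{JXZ} T. Jin, J. Xiong, N. Zhou, \L ojasiewicz--Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains, arXiv:2608.30173.
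\bibitem{Kr} Ju. P. Krasovski\u\i, Isolation of singularities of the Green's function, \emph{Math. USSR-Izv.} 1 (1967).
\bibitem{LRT} A. Lerario, L. Rizzi, D. Tiberio, Sard properties for polynomial maps in infinite dimension, arXiv:2407.02296.
\bibitem{LS} Z. Liu, L. Sun, Nondegeneracy for double-crown nodal solution of Yamabe equation, arXiv:2612.05784.
\bibitem{MW} M. Musso, J. Wei, Nondegeneracy of nodal solutions to the critical Yamabe problem, \emph{Comm. Math. Phys.} 340 (2015).
\bibitem{NP} S. L. N. Neves, A. Pistoia, Nondegeneracy of low-energy nodal solutions to the Yamabe equation, arXiv:2610.40960.
\bibitem{Ru} M. Rupflin, Low energy levels of harmonic spheres in analytic manifolds, arXiv preprint, 2023.
\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).
\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
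\bibitem{SW1} E. M. Stein, G. Weiss, Fractional integrals on $n$-dimensional Euclidean space, \emph{J. Math. Mech.} 7 (1958).
\bibitem{SW2} E. M. Stein, G. Weiss, Interpolation of operators with change of measures, \emph{Trans. Amer. Math. Soc.} 87 (1958).
\bibitem{St} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Math. Z.} 187 (1984).
\bibitem{We} T. Weth, Energy bounds for entire nodal solutions of autonomous superlinear equations, \emph{Calc. Var. Partial Differential Equations} 27 (2006).
\bibitem{Wh} H. Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935).
\bibitem{Wo} R. Wongkew, Volumes of tubular neighbourhoods of real algebraic varieties, \emph{Pacific J. Math.} 159 (1993).
\bibitem{Yin} H. Yin (notes), Local energy finiteness near a two-sphere bubble tree, arXiv:2612.41946.
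\bibitem{Y83} Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983).
\bibitem{Y05} Y. Yomdin, Semialgebraic complexity of functions, \emph{J. Complexity} 21 (2005).
\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
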